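\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mod}{\operatorname{mod}}
\newcommand{\rad}{\operatorname{rad}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\large\bf Wild ends of flat surfaces and non-ergodic step billiards}
\end{center}

\title{}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
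We prove that an infinite step billiard with heights $n^{-a}$, $a>0$, is non-ergodic in almost every direction. In fact it has a bounded first integral whose level sets have measure zero. The same happens to every rational polygon once a slowly tapering staircase, however small, is attached to it. Both results follow from a local criterion. A half-translation surface of finite genus has such first integrals as soon as it has one end whose conformal modulus is accounted for, up to a bounded error, by parallel flat cylinders.
\end{abstract}
\maketitle

A billiard in a rational polygon unfolds to a straight-line flow on a compact flat surface \cite{ZK}, and Kerckhoff, Masur and Smillie proved that such a flow is uniquely ergodic in almost every direction \cite{KMS}. The number and the angles of the cone points have no bearing on this conclusion. When there are infinitely many cone points, they may run off along a cusp or accumulate at a \emph{wild} singularity. The term is due to Bowman and Valdez \cite{BV}, who named straight-line flow as a main reason to study the local structure of such points. One would like to know when a single singularity, or a single end, changes the typical dynamics of the whole surface.

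For surfaces of infinite type and finite area (see \cite{DHV} for background), the main general results are sufficient conditions for ergodicity, due to Hooper \cite{Hoo} and Trevi\~no \cite{Tre}. In infinite area, Fr\k{a}czek and Ulcigrai \cite{FU} found periodic billiards that are non-ergodic in almost every direction. A basic model in finite area is the \emph{infinite step billiard} of Degli Esposti, Del Magno and Lenci \cite{DDL1}, whose table is
\[
\bigcup_{n\ge1}\,[n-1,n]\times[0,p_n],\qquad p_n\searrow0 .
\]
Following Troubetzkoy \cite{Tro}, they showed that for a topologically generic sequence of heights this billiard is ergodic in almost every direction \cite{DDL2}. That argument uses very good approximation by finite polygons. As far as we know, the question has not been decided for any sequence such as $p_n=n^{-2}$.

We show that for these sequences the answer is the opposite of the generic one. Put $\eta_n=1-p_{n+1}/p_n$, and suppose that
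\[
\sum_n\eta_n^2\log(2/\eta_n)<\infty .
\]
This holds for $p_n=n^{-a}$ with any $a>0$, and for $p_n=\exp(-n^b)$ with $0<b<1/2$. Then \emph{in almost every direction the billiard has a bounded invariant function all of whose level sets have measure zero}. No ergodic component has positive measure, even though the orbits are aperiodic and all travel arbitrarily far down the same cusp. No genericity or arithmetic assumption is made on the heights. The phenomenon is local: it persists when the staircase is attached to an arbitrary rational polygon, and the staircase may be chosen bounded and as small as we please (Theorem~\ref{T:billiard} and its corollaries).

The proof does not use renormalization. A first integral of slope $s$ solves $(\partial_x+s\partial_y)F=0$, and for non-real $s$ this is a Cauchy--Riemann equation. We solve it for all slopes in the upper half-plane at once, with bounds good enough to take boundary values. The bounds come from an invariant of an end that we call its \emph{defect}. In the case of a billiard, the defect is the error in Ahlfors' distortion inequality, a quantity familiar from the angular derivative problem \cite{War,RW}. Boundary values of holomorphic functions were used by Forni \cite{For} to study almost every direction on a compact surface. Our dependence on the slope is that of Ahlfors and Bers \cite{AB}.

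In \S\ref{S:definitions} we define the defect and describe our examples. In \S\ref{S:slopes} we set up the family of Riemann surfaces associated to complex slopes. In \S\ref{S:integrals} we prove the general result, Theorem~\ref{T:main}, and in \S\ref{S:billiards} we apply it to billiards. In \S\ref{S:remarks} we compare it with related work and say what remains open.

\section{Basic definitions and examples}\label{S:definitions}

\begin{definition}[Flat surface]
A \emph{flat surface} is a connected Riemann surface $Y$ with a non-zero meromorphic quadratic differential $q$ whose poles are simple. Away from the zeroes and poles there are \emph{flat coordinates} $x+iy$, unique up to sign and translation, in which $q=(\D x+i\,\D y)^2$. Area and slope are measured in these coordinates.
\end{definition}

The straight-line flow lives on the translation surface on which $\sqrt q$ is single-valued. This is a branched double cover of $Y$ unless $q$ is a square. It has infinite genus whenever $q$ has infinitely many poles, even if $Y$ is a plane.

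\begin{definition}[First integral]
A \emph{first integral of slope $s\in\R$} is a bounded measurable function $F:Y\to\C$ such that
\[
(\partial_x+s\,\partial_y)F=0
\]
in the sense of distributions in every flat chart. It is \emph{diffuse} if each of its level sets has zero area.
\end{definition}

A first integral is almost everywhere invariant under the flow of slope $s$, for as long as that flow is defined. If it is diffuse, it splits every invariant set of positive area into two such sets.

The modulus of the annulus $\{1<|z|<R\}$ is $\frac1{2\pi}\log R$. A \emph{vertical cylinder} is an embedded flat annulus $(0,L)\times(\R/c\Z)$ whose closed geodesics are vertical. Its modulus is $L/c$.

\begin{definition}[Finite defect]\label{D:defect}
Suppose that an end of $Y$ has a closed neighborhood $A$ homeomorphic to $S^1\times[0,\infty)$. Let $\Gamma_n$ be the curve $S^1\times\{n\}$, and let $A_n$ be the open annulus between $\Gamma_0$ and $\Gamma_n$. For each $n\ge1$, let $m_n$ be either zero or the modulus of a vertical cylinder that lies between $\Gamma_{n-1}$ and $\Gamma_n$ and is homotopic to them. Put $M_0=0$ and $M_n=m_1+\dots+m_n$. The end has \emph{finite defect} if these choices can be made so that
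\[
\Delta:=\sup_{n\ge1}\,(\Mod A_n-M_n)<\infty .
\]
\end{definition}

The modulus of an annulus is at least the sum of the moduli of disjoint essential subannuli, so $\Mod A_n\ge M_n$. Finite defect says that this inequality is sharp up to a constant. The condition depends only on an arbitrarily small neighborhood of the end.
\medskip

\noindent
\underline{Main hypothesis.}
\emph{The surface $Y$ has finite genus, and at least one of its ends has finite defect.}
\medskip

Nothing is assumed about the other ends, the number of cone points, or the area.

\subsection{Examples}

\begin{example}[Ends that are not punctures]\label{Ex:hyperbolic}
If the annulus $A$ has finite modulus, the defect is finite with all $m_n=0$. At the other extreme, let the end be a removed cone point. Then the defect is infinite, since a small neighborhood of it has infinite modulus and contains no cylinders.
\end{example}

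Our main examples are punctures, and come from billiards.

\begin{definition}[Channel]
A \emph{channel} consists of rectangles
\[
R_n=[x_{n-1},x_n]\times[y_n,y_n+p_n],\qquad n\ge1,
\]
and segments $\gamma_n$, $n\ge0$, of positive length, called \emph{gates}. The gate $\gamma_{n-1}$ lies in the left side of $R_n$, and $\gamma_n$ lies in its right side. The rest of the boundary of each rectangle is a reflecting wall. We require that $x_n\to\infty$ or $\inf|\gamma_n|=0$. Put
\[
L_n=x_n-x_{n-1},\qquad \eta_n=1-\frac{\min\{|\gamma_{n-1}|,|\gamma_n|\}}{p_n}.
\]
The channel is \emph{slowly varying} if
\begin{equation}\label{E:slow}
\sum_{n:\,\eta_n>0}\eta_n^2\Big(\log\frac2{\eta_n}+\frac{p_n}{L_n}\Big)<\infty .
\end{equation}
A \emph{table} is a channel whose first gate is either closed by a wall or opens into a polygon. The polygon must have finitely many sides, each making an angle in $\pi\Q$ with the horizontal.
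\end{definition}

\begin{example}[Step billiards]\label{Ex:step}
Take $x_n=n$, $y_n=0$, $p_n\searrow0$, and let the gates be as large as possible. Then $\eta_n=1-p_{n+1}/p_n$ and $p_n/L_n$ is bounded, so \eqref{E:slow} is the condition in the introduction. For $p_n=n^{-a}$ we have $\eta_n\sim a/n$, and the area is finite when $a>1$. For $p_n=\exp(-n^b)$ with $0<b<1$ we have $\eta_n\sim bn^{b-1}$, so \eqref{E:slow} holds when $b<1/2$.
\end{example}

\begin{example}[A bounded horn]\label{Ex:horn}
Take $x_{n-1}=-1/n$, $y_n=0$ and $p_n=n^{-a}$, again with the largest gates. This is a staircase with corners on the curve $y=|x|^a$. Here $L_n\sim n^{-2}$, so \eqref{E:slow} holds for every $a>1$. The table is bounded and its sides accumulate only at the origin. In the metric completion of the unfolding, the origin gives a wild singularity which is a limit of cone points.
\end{example}

\begin{example}[Barriers]
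In the half-strip $[0,\infty)\times[0,1]$, attach to the floor a vertical barrier of height $b_n\in(0,1)$ at each positive integer $n$. The resulting channel is slowly varying if $\sum b_n^2\log(2/b_n)<\infty$. For instance, one may take $b_n=(n+1)^{-2/3}$.
\end{example}

\section{Complex slopes}\label{S:slopes}

In this section and the next, $Y$ satisfies the main hypothesis, and we keep the notation of Definition~\ref{D:defect}.

\subsection{Closing the surface}

Identify the interior of $A$ conformally with $\{\varrho<|z|<1\}$, where $0\le\varrho<1$ and $\Gamma_0$ corresponds to the unit circle. Filling in $\{|z|\le\varrho\}$ gives a Riemann surface of finite genus. Every such surface embeds conformally in a closed Riemann surface \cite{Boc}. Call this closed surface $S$, and let $g$ be its genus.

Let $D=\{|z|<1\}\subset S$, and let $p$ be its center. Let $D_n\subset D$ be the Jordan domain bounded by $\Gamma_n$, with $D_0=D$. Then $p\in D_n$ for all $n$, and every compact subset of $Y$ lies in $S\setminus D_n$ for large $n$.

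\subsection{A holomorphic family}

For $\tau$ in the upper half-plane $\HH$, let $S_\tau$ be the surface $S$ with the conformal structure given by the Beltrami coefficient
\[
\mu_\tau=\frac{\tau-i}{\tau+i}\,\frac{\bar q}{|q|}\quad\text{on }Y,
\qquad \mu_\tau=0\quad\text{on }S\setminus Y .
\]
Thus $S_i=S$. In a flat chart, $\tau x-y$ is a holomorphic coordinate for $S_\tau$. It follows that:
\begin{enumerate}
\item[(a)] a holomorphic function on $S_\tau$ satisfies $(\partial_x+\tau\partial_y)F=0$ in flat charts;
\item[(b)] a vertical cylinder of modulus $m$ has modulus $m\Im\tau$ in $S_\tau$.
\end{enumerate}

We recall the results of \cite{AB} that we need. A Beltrami coefficient $\mu$ on $\C$ with $\|\mu\|_\infty<1$ belongs to a unique quasiconformal map $f$ of $\C$ fixing $0$ and $1$. If $\mu$ depends holomorphically on a parameter, then $f(z)$ is jointly continuous, and is holomorphic in the parameter for each $z$. These maps form a compact family when $\|\mu\|_\infty$ is bounded away from $1$. Under the same bound, almost everywhere convergence of the coefficients implies locally uniform convergence of the maps.

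Applying this in coordinate discs of $S$ gives charts $(z,\tau)\mapsto(f_\tau(z),\tau)$ on $S\times\HH$. A transition map has the form $(\zeta,\tau)\mapsto(h(\zeta,\tau),\tau)$, where $h$ is continuous, is holomorphic in $\zeta$, and is holomorphic along each graph $\zeta=f_\tau(z)$. Hence $h$ is holomorphic in $\tau$ as well. So $S\times\HH\to\HH$ is a holomorphic family with fibers $S_\tau$, and every point of $S$ defines a constant holomorphic section. We will use Grauert's theorem \cite[Ch.~10]{GR}: the spaces of fiberwise sections of a line bundle on this family form a holomorphic vector bundle over any open set on which their dimension is constant.

From now on $f_\tau$ denotes the normalized map whose coefficient is $\mu_\tau$ on $D$ and $0$ on $\C\setminus D$. Then
\[
t=f_\tau(z)
\]
is a holomorphic coordinate on $D\subset S_\tau$, centered at $p$. Put
\[
r_n(\tau)=\min_{z\in\partial D_n}|f_\tau(z)| ,
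\]
so that the coordinate disc $\{|t|<r_n(\tau)\}$ is contained in $D_n$.

\begin{lemma}\label{L:forms}
There is a basis $\omega_1,\dots,\omega_g$ of holomorphic $1$-forms on $S_\tau$, depending holomorphically on $\tau$, whose expansions
\[
\omega_j=\sum_{k\ge1}a_{jk}(\tau)\,t^{k-1}\,\D t
\]
satisfy $|a_{jk}(\tau)|\,r_n(\tau)^k\le\sqrt k$ for all $j,k,n$ and $\tau$.
\end{lemma}

\begin{proof}
Fix a symplectic homology basis of $S$. The normalized abelian differentials $\theta_1,\dots,\theta_g$ of $S_\tau$ and their period matrix $\Pi$ depend holomorphically on $\tau$ \cite{Ber}. The Gram matrix of the $\theta_j$ for the product $\frac i2\int\alpha\wedge\bar\beta$ is $\Im\Pi>0$. Put $B=(\Pi+iI)^{-1}$ and $\omega_j=\sum_kB_{jk}\theta_k$. Since
\[
(\Pi+iI)(\Pi+iI)^*-(\Pi-iI)(\Pi-iI)^*=4\Im\Pi,
\]
the new Gram matrix $B(\Im\Pi)B^*$ is at most $\frac14I$. Integration over the disc $\{|t|<r_n\}$ now gives $\pi\sum_k|a_{jk}|^2r_n^{2k}/k\le\frac14$.
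\end{proof}

\section{Construction of first integrals}\label{S:integrals}

\begin{theorem}\label{T:main}
Let $Y$ be a flat surface of finite genus with an end of finite defect. Then $Y$ has a diffuse first integral of slope $s$ for almost every $s\in\R$.
\end{theorem}

We will construct meromorphic functions on the surfaces $S_\tau$ with a pole only at $p$. Their size is governed by the radii $r_n(\tau)$, which may become very small as $\tau$ approaches the real axis. The first lemma bounds these radii from below by a holomorphic function. It is the only place where the defect is used.

Write $\rad U$ for the conformal radius at $0$ of a Jordan domain $U\ni0$. We use three classical inequalities (see \cite{Ahl,LV}). By Koebe's theorem, $\rad U\le4\operatorname{dist}(0,\partial U)$. If $\overline U\subset V$, then
\begin{equation}\label{E:reduced}
\rad V\ge e^{2\pi\Mod(V\setminus\overline U)}\rad U .
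\end{equation}
Finally, if $U$ is relatively compact in the unit disc $\mathbb D$, then Gr\"otzsch's ring theorem gives
\begin{equation}\label{E:ring}
2\pi\Mod(\mathbb D\setminus\overline U)\le\log\frac4{\max_{\overline U}|z|}.
\end{equation}

\begin{lemma}\label{L:vector}
There is a holomorphic function $v$ on $\HH$, not identically zero, such that
\[
|v(\tau)|\le r_n(\tau)\,e^{2\pi M_n\Im\tau}\qquad\text{for all }n\ge0\text{ and }\tau\in\HH .
\]
\end{lemma}

\begin{proof}
Let $f^k_\tau$ be the normalized quasiconformal map whose coefficient is $\mu_\tau$ on $D\setminus D_k$ and $0$ elsewhere. It is conformal on $D_k$. Put $\rho_k=\rad D_k$, and define the holomorphic function
\[
v_k(\tau)=\tfrac14\,\rho_k\,(f^k_\tau)'(0)\,e^{-2\pi iM_k\tau}.
\]

\emph{Step 1: the upper bound.} The domain $f^k_\tau(D_k)$ has conformal radius $\rho_k|(f^k_\tau)'(0)|$. For $n<k$, property (b) shows that the annulus $f^k_\tau(D_n\setminus\overline{D_k})$ has modulus at least $(M_k-M_n)\Im\tau$. By \eqref{E:reduced} and Koebe's theorem,
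\begin{equation}\label{E:vk}
|v_k(\tau)|\le\tfrac14\rad\big(f^k_\tau(D_n)\big)\,e^{2\pi M_n\Im\tau}
\le\min_{\partial D_n}|f^k_\tau|\;e^{2\pi M_n\Im\tau}.
\end{equation}
The case $n=0$ shows that the $v_k$ are locally uniformly bounded. Let $v$ be the limit of a subsequence. The coefficient of $f^k_\tau$ converges pointwise to that of $f_\tau$, so $f_\tau^k\to f_\tau$ locally uniformly. The required inequality follows from \eqref{E:vk}.

\emph{Step 2: the limit is not zero.} Since $f^k_i$ is the identity, $v_k(i)=\frac14\rho_ke^{2\pi M_k}$. If $\varrho>0$, this is at least $\varrho/4$.

Suppose that $\varrho=0$. Then $\delta_l:=\max_{\overline{D_l}}|z|$ tends to $0$. Because $A_l$ contains $\{\delta_l<|z|<1\}$, we have
\[
\log(1/\delta_l)\le2\pi\Mod A_l\le2\pi(M_l+\Delta).
\]
Fix $k$, and let $\varphi:D_k\to\mathbb D$ be a Riemann map fixing $0$. As $l\to\infty$,
\[
\max_{\overline{D_l}}|\varphi|=(1+o(1))\,\delta_l/\rho_k .
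\]
The annulus $D_k\setminus\overline{D_l}$ has modulus at least $M_l-M_k$. So \eqref{E:ring} gives
\[
2\pi(M_l-M_k)\le\log\frac{4\rho_k}{\delta_l}+o(1)
\le\log(4\rho_k)+2\pi(M_l+\Delta)+o(1).
\]
Cancelling $M_l$, we find $4\rho_ke^{2\pi M_k}\ge e^{-2\pi\Delta}$ for every $k$. In both cases $v(i)>0$.
\end{proof}

The next lemma is a version of the area theorem on a closed surface. Fix a point $b\in S\setminus D$.

\begin{lemma}\label{L:area}
Let $\Phi$ be holomorphic on $S_\tau\setminus\{p\}$, with $\Phi(b)=0$ and principal part $\sum_{k=1}^mc_kt^{-k}$ at $p$. Then, for every $n$,
\[
|\Phi|\le C_m\max_k|c_k|\,r_n(\tau)^{-k}\qquad\text{on }S\setminus D_n,
\]
where $C_m$ depends only on $m$.
\end{lemma}

\begin{proof}
Use the coordinate $u=t/r_n(\tau)$, and write $\Phi=\sum_{k\ge-m}e_ku^k$ for $0<|u|<1$. Then $e_{-k}=c_kr_n(\tau)^{-k}$. Put $K=\max_{1\le k\le m}|e_{-k}|$. By Stokes' theorem, for $0<\rho<1$,
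\[
0\le\frac i2\int_{S\setminus\{|u|<\rho\}}\D\Phi\wedge\D\bar\Phi=-\pi\sum_{k\ge-m}k\,|e_k|^2\rho^{2k}.
\]
Letting $\rho\to1$ gives $\sum_{k\ge1}k|e_k|^2\le m^2K^2$. Hence $|\Phi-e_0|\le C'_mK$ on the circle $|u|=\frac12$. By the maximum principle, the same bound holds on $S\setminus\{|u|<\frac12\}$. That set contains $S\setminus D_n$, and in particular $b$. Thus $|e_0|\le C_m'K$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L:functions}
There are a closed discrete set $Z\subset\HH$, an integer $d\ge1$, a constant $C$, and non-constant holomorphic functions $\Phi_\tau$ on $S_\tau\setminus\{p\}$, for $\tau\in\HH\setminus Z$, such that:
\begin{enumerate}
\item each $\Phi_\tau$ has a pole at $p$;
\item $\tau\mapsto\Phi_\tau(\xi)$ is holomorphic for each $\xi\ne p$;
\item $|\Phi_\tau|\le C\,r_n(\tau)^{-d}$ on $S\setminus D_n$, for every $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
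By the residue criterion \cite[\S18]{Fors}, $\sum_{k=1}^mc_kt^{-k}$ is the principal part of a function with no other pole on $S_\tau$ if and only if
\begin{equation}\label{E:residue}
\sum_{k=1}^ma_{jk}(\tau)\,c_k=0\qquad(1\le j\le g).
\end{equation}
Let $m$ be the least positive integer such that the $g\times m$ matrix $(a_{jk}(\tau))$ has rank less than $m$ for every $\tau$. Then $m\le g+1$. After renumbering the $\omega_j$, the determinant
\[
W=\det(a_{jk})_{j,k\le m-1}
\]
is not identically zero. An empty determinant is $1$. Let $Z$ be the zero set of $W$.

For $\tau\notin Z$ the matrix has rank exactly $m-1$, and its first $m-1$ rows span its row space. So the solutions of \eqref{E:residue} are the multiples of the vector with entries
\[
c_k=(-1)^{m-k}\det(a_{jl})_{j\le m-1,\ l\le m,\ l\ne k}.
\]
Here $c_m=W\ne0$. Let $\Phi_\tau$ be the function with this principal part that vanishes at $b$. This gives (1).

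Over $\HH\setminus Z$, the functions with at most a pole of order $m$ at $p$ form a space of constant dimension $2$. By Grauert's theorem these spaces form a holomorphic vector bundle. The value at $b$ and the coefficient of $t^{-m}$ trivialize that bundle. Hence $\Phi_\tau$ is a holomorphic section, which proves (2).

Put $d=1+2+\dots+m$. Each term in the determinant $c_k$ has one factor from each column $l\ne k$. Lemma~\ref{L:forms} therefore gives $|c_k|\le C'r_n^{-(d-k)}$, with $C'$ depending only on $m$. Thus $|c_k|r_n^{-k}\le C'r_n^{-d}$ for all $k$, and (3) follows from Lemma~\ref{L:area}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put $F_\tau=v(\tau)^d\,\Phi_\tau$. By Lemmas~\ref{L:vector} and~\ref{L:functions},
\begin{equation}\label{E:bound}
|F_\tau(\xi)|\le C\,e^{2\pi dM_n\Im\tau}\qquad(\xi\in S\setminus D_n).
\end{equation}
So for $\xi\in Y$ the function $\tau\mapsto F_\tau(\xi)$ extends holomorphically across $Z$. For large $n$, its product with $e^{2\pi idM_n\tau}$ is bounded on $\HH$. This exponential factor is continuous and has modulus one on $\R$. By Fatou's theorem, the limit
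\[
F^s(\xi)=\lim_{\eps\searrow0}F_{s+i\eps}(\xi)
\]
exists for almost every $s$. The set of pairs $(\xi,s)$ where it exists is Borel. By Fubini's theorem, for almost every $s$ the function $F^s$ is defined almost everywhere on $Y$. By \eqref{E:bound} it satisfies $|F^s|\le C$.

Let $\psi$ be smooth with compact support in a flat chart. For $\tau\notin Z$, property (a) gives
\[
\int F_\tau\,(\partial_x+\tau\partial_y)\psi\;\D x\,\D y=0 .
\]
Let $\tau=s+i\eps$ tend to $s$, avoiding $Z$. The bound \eqref{E:bound} allows us to use dominated convergence. We conclude that $F^s$ is a first integral of slope $s$.

It remains to show that $F^s$ is diffuse. Choose $\tau_0\notin Z$ with $v(\tau_0)\ne0$. Then $F_{\tau_0}$ is a non-constant meromorphic function on a closed surface, so its fibers are finite. Hence $F_{\tau_0}(\xi)\ne F_{\tau_0}(\xi')$ for almost every pair $(\xi,\xi')\in Y\times Y$. For such a pair and large $n$, the function
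\[
\tau\longmapsto e^{2\pi idM_n\tau}\big(F_\tau(\xi)-F_\tau(\xi')\big)
\]
is bounded, holomorphic, and not identically zero. Its boundary values are therefore non-zero almost everywhere \cite[Ch.~2]{Dur}. By Fubini's theorem again, for almost every $s$ the set
\[
\{(\xi,\xi')\mid F^s(\xi)=F^s(\xi')\}
\]
is null in $Y\times Y$. So every level set of $F^s$ has zero area.
\end{proof}

Together with Example~\ref{Ex:hyperbolic}, the theorem shows that ergodicity restricts the conformal type.

\begin{corollary}\label{C:type}
Let $Y$ be a flat surface of finite genus whose straight-line flow is defined almost everywhere and ergodic for a set of directions of positive measure. Then every end of $Y$ with an annular neighborhood is conformally a puncture.
\end{corollary}

\section{Billiards}\label{S:billiards}

Let $T$ be a table, and let $G\subset\mathrm O(2)$ be the finite group generated by the linear parts of the reflections in its walls. The unfolding $X$ is the translation surface glued from the copies $hT$, $h\in G$. For all but finitely many directions $\theta$, the billiard flow on the invariant surface $T\times G\theta$ is the straight-line flow on $X$ in direction $\theta$. We call it the \emph{billiard flow in direction $\theta$}.

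\begin{theorem}\label{T:billiard}
Let $T$ be a table whose channel is slowly varying.
\begin{enumerate}
\item For almost every $\theta$, the billiard flow in direction $\theta$ is defined almost everywhere for all time, and has a bounded invariant function whose level sets have measure zero. In particular, it has no ergodic component of positive measure.
\item For all but countably many $\theta$, every forward orbit that is defined for all time enters $R_n$ for arbitrarily large $n$.
\end{enumerate}
\end{theorem}

Put $Y=X/\{\pm I\}$ if $-I\in G$, and $Y=X$ otherwise. Each vertex of $T$ gives cone points whose angles are multiples of $\pi$, so $Y$ is a flat surface.

The horizontal and vertical reflections agree up to sign. Hence, in $Y$, each copy of the channel is glued along all of its walls to one other copy. The two form a \emph{doubled channel}, which is a half-open annulus. The complement of the finitely many doubled channels is relatively compact, so $Y$ has finite genus. We consider the doubled channel that contains the original copy.

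\begin{proposition}\label{P:defect}
If the channel is slowly varying, the corresponding end of $Y$ has finite defect.
\end{proposition}

\begin{proof}
Condition \eqref{E:slow} implies that $\eta_n\to0$. After moving finitely many rectangles into the polygon, we may assume that $\gamma_0$ is not a wall and that $\eta_n\le\frac12$ for all $n$. Let $\Gamma_n$ be the double of $\gamma_n$. The double of $R_n$, without its vertical sides, is a vertical cylinder of modulus $m_n=L_n/(2p_n)$ between $\Gamma_{n-1}$ and $\Gamma_n$.

By symmetry, $\Mod A_N$ is half the extremal distance from $\gamma_0$ to $\gamma_N$ in $R_1\cup\dots\cup R_N$. This extremal distance is the infimum of the Dirichlet integral $\mathcal D(\psi)$ over functions $\psi$ equal to $0$ on the lower wall and $1$ on the upper wall \cite[Ch.~4]{Ahl}. We choose the function $\psi$ that has these boundary values, is affine on each gate, and is harmonic inside each rectangle.

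Consider one rectangle, translated to $[0,L]\times[0,p]$, and write $\eta=\eta_n$. On it,
\[
\psi=y/p+h^-+h^+,
\]
where $h^+$ is harmonic and vanishes on all sides but the right one, and $h^-$ is harmonic and vanishes on all sides but the left one. Since $h^\pm$ vanish on the top and bottom, $\int\partial_yh^\pm=0$. Therefore
\[
\mathcal D(\psi)=L/p+\mathcal D(h^-+h^+)\le L/p+2\mathcal D(h^-)+2\mathcal D(h^+).
\]

Let the right gate be $\{L\}\times[\alpha p,(1-\beta)p]$, so that $\alpha+\beta\le\eta$. The function $h^+(L,\cdot)$ is piecewise linear and vanishes at $0$ and $p$. Its slope jumps by $\pm1/((1-\alpha-\beta)p)$ at the ends of the gate. Two integrations by parts show that its sine coefficients $s_k$ satisfy
\[
|s_k|\le\frac{2\,(|\sin\pi k\alpha|+|\sin\pi k\beta|)}{\pi^2k^2(1-\eta)}
\le\min\Big\{\frac{2\eta}k,\frac1{k^2}\Big\}.
\]
Separation of variables and the inequality $\coth u\le1+1/u$ give
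\[
\mathcal D(h^+)=\frac\pi2\sum_{k\ge1}k\,s_k^2\coth\frac{\pi kL}p
\le\frac\pi2\sum_{k\ge1}k\,s_k^2+\frac p{2L}\sum_{k\ge1}s_k^2 .
\]
If $\eta=0$ this vanishes. Otherwise, splitting the first sum at $k=1/\eta$, we get
\[
\mathcal D(h^+)\le C\eta^2\Big(\log\frac2\eta+\frac pL\Big)
\]
with an absolute constant $C$. The same bound holds for $h^-$. Summing over the rectangles, we see that $\Mod A_N-M_N$ is at most $2C$ times the series in \eqref{E:slow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:billiard}]
Fix a direction. The orbits that hit a vertex form a null set. Any other orbit that is not defined for all time must cross all sufficiently distant gates within a bounded time. This is impossible if $x_n\to\infty$. If instead $\inf|\gamma_n|=0$, it occurs only on a null set: the points of $X$ that cross a copy of $\gamma_n$ within time $t_0$ have area at most $|G|\,t_0\,|\gamma_n|$.

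By Proposition~\ref{P:defect} and Theorem~\ref{T:main}, the surface $Y$ has a diffuse first integral for almost every slope. Its lift to $X$ is the invariant function required in (1).

For (2), let $T_n$ be the rational polygon obtained from $T$ by closing the gate $\gamma_n$ and discarding what lies beyond it. Outside a countable set of directions, every infinite orbit in each $T_n$ is dense \cite{ZK}. An orbit of $T$ that never enters $R_n$ would be an orbit of $T_n$ that is not dense.
\end{proof}

\begin{corollary}
The infinite step billiard is non-ergodic in almost every direction when $p_n=n^{-a}$ with $a>0$, and when $p_n=\exp(-n^b)$ with $0<b<1/2$. The same holds with any rational polygon attached as in the definition of a table.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{T:billiard} to Example~\ref{Ex:step}.
\end{proof}

\begin{corollary}
Let $P$ be a rational polygon and $U$ a neighborhood of a point in the interior of one of its sides. Then $P$ can be enlarged inside $U$ to a bounded table, with sides accumulating at only one point, whose billiard flow has no ergodic component of positive measure in almost every direction.
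\end{corollary}

\begin{proof}
Rotate $P$ so that the given side is vertical, with $P$ locally on its left. Condition \eqref{E:slow} is invariant under scaling, so we may attach a small copy of the horn of Example~\ref{Ex:horn}.
\end{proof}

\section{Final remarks}\label{S:remarks}

Every truncation $T_n$ of one of our tables is uniquely ergodic in almost every direction, by \cite{KMS}. Theorem~\ref{T:billiard} shows that this property does not pass to the limit for the most regular sequences of steps. The non-ergodic billiards of \cite{FU} arise in a different way. They have infinite area, and the proof uses their periodicity and the Kontsevich--Zorich cocycle of a compact quotient. Our tables need have no symmetry, and may have finite area.

\v{S}ari\'c \cite{Sar} proved that a Riemann surface is parabolic exactly when, for each integrable holomorphic quadratic differential on it, the horizontal cross-cuts form a null set. On a non-parabolic surface this yields some differential with escaping leaves. Corollary~\ref{C:type} concerns every differential, including those for which almost no leaf escapes. It also bears on the paper surfaces of de~Carvalho and Hall \cite{dCH}, who gave a metric condition for the conformal structure to extend across an isolated singular point. Ergodicity in a set of directions of positive measure is a dynamical condition with the same consequence. The converse of Corollary~\ref{C:type} is false. For a step billiard $M_n\to\infty$, so the end is a puncture.

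\begin{remark}
We have not shown that \eqref{E:slow} is necessary for non-ergodicity. Our criterion does not apply to the heights $p_n=2^{-n}$ studied in \cite{DDL1}, nor to $p_n=\exp(-n^b)$ with $b\ge1/2$. We also do not know whether the first integrals can be taken continuous, or whether their level sets are the ergodic components.
\end{remark}

Rationality of the polygon was used only to make the genus of $Y$ finite. Billiards in all triangles with an irrational angle have recently been shown to be ergodic \cite{OAI}. It is natural to ask whether a slowly varying channel destroys that property too.

\end{document}
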